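# Efficient Completion of Random Tensors of Growing Rank from Uniform Samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** An order-$d$ tensor of side $p$ and Tucker rank $r$ can be completed quickly from about $r^d+dpr$ entries if their positions can be designed, as in the Cross scheme. For uniformly random positions and $r\ge2$, published polynomial-time guarantees require at least $p^{d/2}$ entries, and this is often regarded as a computational barrier. We show that random tensors do not face this barrier, even when the rank grows polynomially with the dimension. For Gaussian factors, a Gaussian core and any $r\le\sqrt p/\mathrm{polylog}(p)$, a polynomial-time procedure recovers the tensor from $pr^d\,\mathrm{polylog}(p)$ uniformly sampled entries. Under entrywise noise of relative size up to $c/\sqrt{\log p}$, it attains the optimal rate of estimation. More generally, we bound the sample size for an arbitrary core by the least singular value of an explicit linear map. As a consequence, $p\cdot\mathrm{poly}(r,1/\rho,\log p)$ entries suffice for every core after a random perturbation of size $\rho$.

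## 1. Introduction

Multi-way data in imaging, recommender systems and scientific computing are rarely observed in full. Tensor completion uses low-rank structure to fill in the missing part. A tensor of order $d$, side $p$ and Tucker rank $(r,\dots,r)$ has
$$\mathrm{df}=r^d+dr(p-r)$$
degrees of freedom. Zhang (2019) showed that exactly this many noiseless entries suffice for fast recovery when they form a *Cross*, that is, a small body together with a few arms.

The picture is different when entries are sampled uniformly at random. With unlimited computation, a sample size nearly linear in $p$ is enough (Ghadermarzy, Plan and Yılmaz, 2019; Hamaguchi and Tanigawa, 2024). Efficient methods need far more. Sum-of-squares, spectral and nonconvex methods all pay a factor $p^{d/2}$ (Barak and Moitra, 2016; Montanari and Sun, 2018; Xia and Yuan, 2019). For example, up to logarithms, Xia, Yuan and Zhang (2021) require
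$$r^{(d-1)/2}p^{d/2}+r^{d-1}p \tag{1.1}$$
entries. Connections with random constraint satisfaction suggest that a gap is unavoidable for some noisy instances (Barak and Moitra, 2016; Bangachev et al., 2024).

Recent work therefore obtains linear dependence on $p$ by changing the problem. It either designs the samples (Luo et al., 2026) or assumes side information (Yu and Xi, 2022; Li and Ng, 2026). Luo et al. observe that, for rank greater than one, the existing results under uniform sampling all support the conjectured gap. Zhang (2019, Section 6) asked whether the ideas behind Cross can give efficient algorithms under uniform sampling.

This paper studies whether a *typical* low-rank tensor needs $p^{d/2}$ uniform samples, particularly when its rank grows with $p$. We use the model with Gaussian core and factors on which Cross was tested in simulation. We prove that
$$N=pr^d\,\mathrm{polylog}(p) \tag{1.2}$$
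uniform samples suffice in polynomial time, with no side information, for all $r\le\sqrt p/\mathrm{polylog}(p)$.

Up to logarithms, (1.2) improves on (1.1) for $r<p^{1/4}$ when $d=3$, for $r<p^{2/5}$ when $d=4$, and over the whole range when $d\ge5$. If $r=p^\alpha$ with $0<\alpha<1/2$, it is at most $\mathrm{df}^{1+1/(\alpha d)+o(1)}$. The exponent thus approaches the counting bound as the order increases.

The idea is to postpone the signs. Averaging a centered random tensor over all but two modes destroys its signal. Averaging its entrywise *square* does not, and gives a matrix of rank $r(r+1)/2$. From such matrices we recover the core and each factor row up to sign. The missing signs satisfy linear equations over $\mathbb F_2$. Once these are solved, the projection form of the Cross formula assembles the tensor. The analysis requires that no stage lose a power of $r$, and it rests on a sharp bound for the least singular value of a structured random map.

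Several ingredients come from earlier work.

- Elimination over $\mathbb F_2$ was used for rank-one completion by Stephan and Zhu (2024) and Gomez-Leos and López (2024).
- Passing to low-order marginals is the basis of Yu and Xi (2022), and is familiar from planted constraint satisfaction (Feldman, Perkins and Vempala, 2015).
- Spectral estimation from squared responses comes from phase retrieval (Netrapalli, Jain and Sanghavi, 2013).
- Chen et al. (2022) used third moments to identify quadratic forms of a Gaussian vector.
- Our net argument uses the random rounding of Livshyts (2021).

Section 2 presents the model and the procedure, Section 3 states the guarantees, and Section 4 discusses their limits. All proofs are in the Supplement.

## 2. Completion from Uniform Measurements: Methodology

### 2.1 Basic Notations and Preliminaries

The order $d\ge3$ is fixed, and $c,C>0$ denote constants depending only on $d$. We write $|\cdot|$ for the Euclidean norm. The spectral, Frobenius and Hilbert–Schmidt norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\rm HS}$, and $\|\cdot\|_{2,\infty}$ is the largest row norm.

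A tensor $\mathbf T$ is also viewed as a multilinear form $\mathbf T(x_1,\dots,x_d)$ and as a vector. We abbreviate $\mathbf T\times_1E_1\cdots\times_dE_d$ to $\mathbf T\times\{E_t\}$. The matricization with rows indexed by the modes in $I\subset[d]$ is $\mathcal M_I(\mathbf T)$.

Let $\mathbb S$ be the space of symmetric $r\times r$ matrices with the Frobenius inner product, and let $m=\dim\mathbb S=r(r+1)/2$. For $\mathbf T\in(\mathbb R^r)^{\otimes d}$ and $s\neq t$, define a linear map $\Phi_{ts}:\mathbb S\to\mathbb S$ by
$$\langle\Phi_{ts}(aa^\top),bb^\top\rangle=\|\mathbf T\times_ta^\top\times_sb^\top\|_{\rm HS}^2 .$$
The quantity that governs our sample size is
$$\gamma(\mathbf T)=\min_t\ \min_{A\in\mathbb S,\ \|A\|_F=1}\Big(\sum_{s\ne t}\|\Phi_{ts}(A)\|_F^2\Big)^{1/2}.$$

### 2.2 Uniform Tensor Measurements

Let $r\ge2$ and $\mathbf X=\mathbf S\times\{U_t\}$, where the $U_t\in\mathbb R^{p\times r}$ have independent $N(0,1)$ entries. Write $u_{ti}$ for row $i$ of $U_t$. We observe $N$ independent pairs $(\omega,Y)$, where
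$$\omega\sim\mathrm{Unif}([p]^d),\qquad Y=\mathbf X_\omega+Z,\qquad Z\sim N(0,\sigma^2).$$
The scale and conditioning of the core are described by a number $\kappa\ge1$ with
$$\tfrac12\le\|\mathbf S\|_{\rm HS}\le2,\qquad \sigma_r^2(\mathcal M_t(\mathbf S))\ge\frac1{\kappa r},\qquad\|\mathcal M_I(\mathbf S)\|^2\le\frac\kappa r \tag{2.1}$$
for all $t$ and all nonempty proper $I\subset[d]$. Typical entries of $\mathbf X$ are then of order one.

Fix disjoint blocks $\Omega_0,\dots,\Omega_3\subset[p]$ of size $n=\lfloor p/4\rfloor$. We call $\Omega_0^d$ the *body*. It serves only to sort the observations. Its core in orthonormal coordinates is, up to scale,
$$\mathbf S^{(B)}=\mathbf S\times\{\Sigma_t^{1/2}\},\qquad\Sigma_t=\frac1n\sum_{i\in\Omega_0}u_{ti}u_{ti}^\top .$$

### 2.3 Recovery Algorithm

The inputs are $r$, $\kappa$ and a lower bound $\gamma$ for $\gamma(\mathbf S^{(B)})$. Let $C_0$ be a large constant and $\tau$ a small one, and put
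$$\varepsilon=(\kappa\log p)^{-C_0},\qquad D=\varepsilon^{-2}(\gamma^{-2}+r^{d-1}).$$
Reserve $N'=\lfloor(1-1/\log p)N\rfloor$ observations for the last step. From the others, take six batches whose sizes are independent Poisson variables of mean $pD$. For a region $\mathcal R\subset[p]^d$ and a batch, write
$$\hat{\mathbb E}_{\mathcal R}[\psi]=\frac{p^{d-1}}{D|\mathcal R|}\sum_{(\omega,Y):\ \omega\in\mathcal R}\psi(\omega,Y).$$
This is unbiased for the average of $\psi$ over $\mathcal R$ and the noise. Steps 1(a), 1(b), 3, 4, 5(a) and 5(b) each use their own batch.

**Step 1 (Quadratic features).**

(a) For each $t$, form the matrix $\hat W_t$ with rows $i\in\Omega_0$ and columns $(s,j)$, where $s\ne t$ and $j\in\Omega_0$. Its entries are $\hat{\mathbb E}_{\mathcal R}[Y^2]$ for $\mathcal R=\{\omega\in\Omega_0^d:\omega_t=i,\ \omega_s=j\}$. Center its columns. Let the columns of $F_t\in\mathbb R^{n\times(m+1)}$ be the all-ones vector and $\sqrt n$ times the top $m$ left singular vectors. Set to zero every row $F_{t,i}$ of norm above $r\log^2p$.

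(b) For $i\in[p]$, use the arm $\mathcal R=\{\omega:\omega_t=i,\ \omega_s\in\Omega_0\text{ for }s\ne t\}$ to compute
$$y_{ti}=\hat{\mathbb E}_{\mathcal R}\big[Y^2\,(F_{s,\omega_s})_{s\ne t}\big].$$
Take the mean $\bar y_t$ and the covariance of $\{y_{ti}:i\in\Omega_0\}$. Let the rows of $A_t$ be the top $m$ eigenvectors of this covariance, each divided by the square root of its eigenvalue. Set $f_{ti}=A_t(y_{ti}-\bar y_t)$.

**Step 2 (Rows up to scalars).** For each $t$, let $j\in\Omega_1$ maximize $|f_{tj}|$. Let $v_1,\dots,v_r$ be the eigenvectors for the $r$ largest eigenvalues of
$$Q_t=\frac1{nr}\sum_{i\in\Omega_1\setminus\{j\}}\langle f_{tj},f_{ti}\rangle f_{ti}f_{ti}^\top,$$
with $v_1$ signed so that $\langle v_1,f_{tj}\rangle\ge0$. Set
$$\xi_{ti}=\big(1+\sqrt2\langle v_1,f_{ti}\rangle,\ \langle v_2,f_{ti}\rangle,\dots,\langle v_r,f_{ti}\rangle\big).$$

**Step 3 (Core up to sign).** Put $\tilde u_{ti}=\xi_{ti}/\max\{(\xi_{ti})_1,\sqrt\varepsilon\}^{1/2}$ and form the $r^d\times r^d$ matrix
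$$\hat P=\hat{\mathbb E}_{\Omega_2^d}\Big[Y^2\bigotimes_t(\tilde u_{t\omega_t}\tilde u_{t\omega_t}^\top-I)\Big].$$
If $r>\varepsilon^{-1/(16d)}$, let $\hat{\mathbf S}$ be its top unit eigenvector times $(\lambda_{\max}(\hat P)/2)^{1/2}$. Otherwise, let $\alpha\in[r]^d$ maximize $\hat P_{\alpha\alpha}$ and define $\hat{\mathbf S}$ by the linear equations
$$\langle\hat{\mathbf S},x_\beta\rangle=(2^{-d}x_\beta^\top\hat Px_\beta)_+^{1/2},\qquad x_\beta=\bigotimes_t\Big(e_{\alpha_t}+\frac{e_{\beta_t}}{5d}\Big),\quad\beta\in[r]^d.$$

**Step 4 (Signs).** Let $\tilde{\mathbf X}_\omega=\hat{\mathbf S}(\xi_{1\omega_1},\dots,\xi_{d\omega_d})$. For each observation in $\Omega_3^d$ with $|Y|>\tau$ and $|\tilde{\mathbf X}_\omega|>\tau$, impose
$$\prod_t\chi_{t\omega_t}=\mathrm{sgn}(Y\tilde{\mathbf X}_\omega),\qquad\chi_{ti}\in\{\pm1\}.$$
Find any solution by elimination over $\mathbb F_2$. Set $z_{ti}=\chi_{ti}\xi_{ti}$ for $i\in\Omega_3$.

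**Step 5 (Cross assembly).**

(a) Compute $\hat{\mathbf B}=\hat{\mathbb E}_{\Omega_3^d}[Y\bigotimes_tz_{t\omega_t}]$.

(b) For $i\in[p]$, let row $i$ of $\hat M_t$ be $\hat{\mathbb E}_{\mathcal R}[Y\bigotimes_{s\neq t}z_{s\omega_s}]$, where $\mathcal R=\{\omega:\omega_t=i,\ \omega_s\in\Omega_3\text{ for }s\ne t\}$. Set $\hat U_t=\hat M_t\mathcal M_t(\hat{\mathbf B})^\dagger$.

**Step 6 (Refinement).** For $\theta=(\mathbf T,V_1,\dots,V_d)$, let $\mathcal X(\theta)=\mathbf T\times\{V_t\}$, with derivative $J_\theta$. Start from $\theta^0=(\hat{\mathbf B},\hat U_1,\dots,\hat U_d)$ and define the convex set
$$\Theta=\Big\{\theta:\ \|\mathbf T-\hat{\mathbf B}\|_{\rm HS}\le\sqrt{\varepsilon/r},\quad\|V_t-\hat U_t\|_{2,\infty}\le\sqrt\varepsilon,\quad\hat U_t^\top(V_t-\hat U_t)=0\Big\}.$$
Let $\|\cdot\|_N$ be the root mean square over the reserved observations. Iterate
$$\theta^{k+1}=\mathop{\rm arg\,min}_{\theta\in\Theta}\big\|Y-\mathcal X(\theta^k)-J_{\theta^0}(\theta-\theta^k)\big\|_N,$$
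and output $\hat{\mathbf X}^k=\mathcal X(\theta^k)$ in factored form.

The procedure uses only linear algebra and convex quadratically constrained programs of size polynomial in $N$. As usual, we treat these operations as exact. Each can be performed to any number of digits in polynomial time.

## 3. Theoretical Analysis

We begin with a guarantee for an arbitrary core.

**Theorem 1.** *There are constants $c_0,C_0,\tau,p_0$, depending only on $d$, such that the following holds. Let $p\ge p_0$, and let $\mathbf S$ be a fixed core satisfying (2.1). Suppose*
$$p\ge r^2/\varepsilon^2,\qquad\varepsilon^{-3}p\,(\gamma^{-2}+r^{d-1})\le N\le p^d,\qquad\sigma\le c_0/\sqrt{\log p}.$$
*Then, outside an event of probability at most $p^{-10}$, the inequality $\gamma(\mathbf S^{(B)})\ge\gamma$ implies that for all $k\ge0$,*
$$p^{-d/2}\|\hat{\mathbf X}^k-\mathbf X\|_{\rm HS}\le\Big(1+\frac C{\log p}\Big)\sigma\sqrt{\frac{\rm df}N}+2^{-k}\|\mathbf S\|_{\rm HS}. \tag{3.1}$$

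When $\sigma=0$, the iterates converge geometrically to $\mathbf X$ on one fixed sample. The next theorem evaluates $\kappa$ and $\gamma$ and gives our main result.

**Theorem 2 (Random and smoothed cores).** *Let $\mathbf G$ have independent $N(0,1)$ entries, independent of the $U_t$, and let $0<\delta<1$. Consider either of the following models.*

1. *$\mathbf S=r^{-d/2}\mathbf G$. Put $\vartheta=2/\delta$.*
2. *$\mathbf S=\mathbf S_0+\rho r^{-d/2}\mathbf G$, where $\mathbf S_0$ is fixed, $\|\mathbf S_0\|_{\rm HS}\le1$ and $0<\rho\le1$. Put $\vartheta=2r/(\delta\rho)$.*

*Suppose $p\ge p_0$ and, for a large constant $C_1$,*
$$p\ge r^2(\vartheta\log p)^{C_1},\qquad pr^d(\vartheta\log p)^{C_1}\le N\le p^d .$$
*Then, with probability at least $1-\delta-p^{-9}$, the normalized core satisfies (2.1) with $\kappa\le\vartheta^C$, and*
$$\gamma(\mathbf S^{(B)})\ge\vartheta^{-C}r^{-d/2}\|\mathbf S\|_{\rm HS}^2. \tag{3.2}$$
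*On the same event, if $\sigma\le c\|\mathbf S\|_{\rm HS}/\sqrt{\log p}$, the procedure achieves (3.1) after a data-driven rescaling of the responses.*

Taking $\delta=1/\log p$ in the first model gives (1.2). The statistical term in (3.1) has the optimal order.

**Theorem 3 (Lower bound).** *In the first model of Theorem 2, suppose $p\ge Cr$, $N\ge pr^d$ and $0<\sigma\le1$. Then every estimator satisfies*
$$\mathbb E\,p^{-d}\|\hat{\mathbf X}-\mathbf X\|_{\rm HS}^2\ge c\,\sigma^2\,\mathrm{df}/N.$$

**Remark 1.** The order $r^{-d/2}$ in (3.2) is sharp for Gaussian cores. Section A.3 shows that $(\Phi_{ts})_{s\neq t}$ is a rank-one map plus a map of Hilbert–Schmidt norm $O_P(r^{1-d/2})$. Its least singular value is therefore $O_P(r^{-d/2})$.

**Remark 2.** These results are consistent with the hardness evidence cited in Section 1. Step 4 needs error-free parity equations, and the noise condition ensures that large observations have the correct sign.

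## 4. Discussions

For random tensors, uniform sampling permits efficient completion with a sample size linear in the dimension and linear in the size of the core, up to logarithms. Three limitations remain.

First, we do not prove that $pr^d$ is optimal among efficient procedures. Remark 1 shows only that Theorem 1 cannot give less. It is open whether $r^d+pr$ can be reached.

Second, Steps 2 and 3 use Gaussian moment identities, and the core must be nondegenerate. For example, a diagonal core has $\gamma(\mathbf S)=0$.

Third, the logarithmic powers have not been optimized, and we make no claim about performance at moderate $p$.

---

# Supplement

## A. Proofs

### A.1 Conventions and Standard Facts

In the proof of Theorem 1, $x\lesssim y$ means $x\le(\kappa\log p)^Cy$ with $C$ *independent of $C_0$*. We choose $C_0$ last, so any quantity shown to be $\lesssim\varepsilon^c$ is at most $1/\log p$.

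Each probabilistic estimate below can be made to fail with probability at most $p^{-A}$, for any fixed $A$, by adjusting constants. We intersect at most $p^{C}$ such events and do not repeat this qualification. Put $q=\lceil\log p\rceil$.

Besides the Davis–Kahan, Wedin, Vapnik–Chervonenkis and bounded-differences inequalities, we use three facts.

- **Bernstein** (Tropp, 2012). Let $W=\sum M_k$ be a sum of independent $a_1\times a_2$ matrices of norm at most $b$. Suppose $\|\mathbb E\sum M_kM_k^\top\|$ and $\|\mathbb E\sum M_k^\top M_k\|$ are at most $v$. Then $\|W-\mathbb EW\|\le C(\sqrt{vx}+bx)$ except with probability $(a_1+a_2)e^{-x}$. By a binomial limit, the same holds for Poisson sums. When a norm bound holds only with high probability, we truncate. All such summands have polynomially bounded second moments, so the change in the mean is negligible.
- **Hypercontractivity** (Janson, 1997). A scalar or vector polynomial $g$ of degree $k$ in standard Gaussians has $\|g\|_{L^q}\le(q-1)^{k/2}\|g\|_{L^2}$. In particular, $|g|\lesssim\|g\|_{L^2}$ for bounded $k$.
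- **Anticoncentration** (Carbery and Wright, 2001). For scalar $g$ as above, $\mathbb P(|g|\le x\|g\|_{L^2})\le Ckx^{1/k}$.

For $c_0$ small, all noise variables in the six batches are at most $\tau$ in absolute value. We may therefore replace them by $Z1_{\{|Z|\le\tau\}}$, which is centered with some variance $\sigma_0^2\le1$. The batches fit in the available sample because $pD\le\varepsilon N$.

Define
$$h(u)=(uu^\top-I)/\sqrt2\in\mathbb S,\qquad\bar h=(1,h),\qquad\bar f=(1,f).$$
For Gaussian $u$, the coordinates of $\bar h(u)$ are orthonormal in $L^2$. For a given mode and block, let $H$ and $\bar H$ have rows $h_{ti}=h(u_{ti})$ and $\bar h_{ti}$.

Gaussian tail bounds and hypercontractivity give
$$|u_{ti}|^2+|\bar h_{ti}|\le Cr\log p,\qquad|\mathbf X_\omega|\lesssim1,\qquad|\mathbf S(u_{1\omega_1},\dots,\cdot,\dots,u_{d\omega_d})|\lesssim1. \tag{A.1}$$
Bernstein's inequality and $r/\sqrt p\le\varepsilon$ give, on every block,
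$$\|n^{-1}\bar H^\top\bar H-I\|+\Big\|n^{-1}\sum_iu_{ti}u_{ti}^\top-I\Big\|\lesssim\varepsilon,\qquad\sup_{|w|=1}n^{-1}\sum_i\langle w,u_{ti}\rangle^4\le4. \tag{A.2}$$
The last bound follows from the first, since $\langle w,u\rangle^2=1+\sqrt2\langle ww^\top,h(u)\rangle$. Likewise, $\|p^{-1}U_t^\top U_t-I\|\lesssim\varepsilon$.

Finally, for some constant $c_1>0$,
$$n^{-1}\sum_{i\in\Omega'}\bar h_{ti}\bar h_{ti}^\top\succeq cI\quad\text{for all }\Omega'\subset\Omega_0\text{ with }|\Omega'|\ge(1-c_1)n. \tag{A.3}$$
Indeed, Paley–Zygmund and hypercontractivity give $\mathbb P(|\langle w,\bar h\rangle|\ge1/2)\ge3c_1$ for every unit $w$. These events form a class of VC dimension $O(m)$, and $m=o(n)$. Hence all their empirical frequencies are at least $2c_1$, which proves (A.3).

### A.2 Proof of Theorem 1

Assume $\gamma(\mathbf S^{(B)})\ge\gamma$. The steps below correspond to those of the algorithm. We omit the mode index when it is clear.

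***Step 1.*** By the *body data* we mean the factor rows in $\Omega_0$ and the Step 1 observations in $\Omega_0^d$. We show that there are $\Lambda_t$, $b_t$ and an isometric identification of $\mathbb R^m$ with $\mathbb S$, all determined by the body data, such that
$$f_{ti}=\Lambda_th_{ti}+b_t+e_{ti},\qquad\|\Lambda_t-I\|+|b_t|\lesssim\varepsilon,\qquad\|(e_{ti})_{i\in[p]}\|\lesssim\varepsilon\sqrt p. \tag{A.4}$$
Here $(e_{ti})_i$ is the matrix with rows $e_{ti}$. We also show that, given all factors and the body data, the $e_{ti}$ with $i\notin\Omega_0$ are independent and satisfy $\|\langle w,e_{ti}\rangle\|_{L^q}\lesssim\varepsilon|w|$.

*The marginals.* Let $\Psi_{ts}$ be the map $\Phi_{ts}$ for the core obtained by multiplying $\mathbf S$ by $\Sigma_l^{1/2}$ in the modes $l\ne t,s$. Fix $\omega_t=i$ and $\omega_s=j$, and average over the other indices in $\Omega_0$. The average of $\mathbf X_\omega^2$ is exactly
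$$\langle\Psi_{ts}(u_{ti}u_{ti}^\top),u_{sj}u_{sj}^\top\rangle=\langle\iota\Psi_{ts}(I+\sqrt2h_{ti}),\bar h_{sj}\rangle, \tag{A.5}$$
where $\iota(B)=(\mathrm{tr}B,\sqrt2B)$. Note that $|\iota(B)|\ge\|B\|_F$.

The map $\Phi_{ts}$ of $\mathbf S^{(B)}$ is $A\mapsto\Sigma_s^{1/2}\Psi_{ts}(\Sigma_t^{1/2}A\Sigma_t^{1/2})\Sigma_s^{1/2}$. By (A.2), the stacked map $(\Psi_{ts})_{s\ne t}$ thus has least singular value at least $\gamma/4$.

Let $\Pi_0=I-n^{-1}\mathbf 1\mathbf 1^\top$. Centering removes $\sigma_0^2$ and the term $I$ in (A.5). Hence, given the factors, $\Pi_0\mathbb E\hat W_t$ has rank $m$, has the column space of $\Pi_0H$, and has $m$-th singular value at least $c\gamma p$.

Bernstein's inequality applies with $b\lesssim p/D$ and $v\lesssim p^2/D$. It gives
$$\|\hat W_t-\mathbb E\hat W_t\|\lesssim p/\sqrt D\le\varepsilon\gamma p.$$
By Wedin's theorem and (A.2), before trimming we have $F_t=\bar HO+E$, with $O$ orthogonal and $\|E\|\lesssim\varepsilon\sqrt n$.

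By (A.1), every trimmed row has $|E_i|\ge r$. The number of such rows is at most $\|E\|_F^2/r^2\lesssim\varepsilon^2n$. After trimming, (A.3) therefore yields
$$\sigma_{\min}(n^{-1}F_t^\top\bar H)\ge c,\qquad\|F_t\|\le\sqrt n,\qquad\|F_t\|_{2,\infty}\lesssim r.$$

*The arms.* By (A.5), we can write $y_i=\Gamma h_i+y^\circ+e_i^\circ$ for every $i\in[p]$. Here $e_i^\circ$ is the centered sampling error, $y^\circ$ does not depend on $i$, and
$$\Gamma=\sqrt2\,\big(n^{-1}F_s^\top\bar H_s\,\iota\Psi_{ts}\big)_{s\ne t},\qquad\sigma_{\min}(\Gamma)\ge c\gamma.$$
In any unit direction, $e_i^\circ$ has variance $\lesssim1/D$ and jumps $\lesssim r/D\le D^{-1/2}$. The scalar and matrix Bernstein inequalities give
$$\|\langle w,e_i^\circ\rangle\|_{L^q}\lesssim\varepsilon\gamma|w|,\qquad\|(e_i^\circ)_i\|\lesssim\varepsilon\gamma\sqrt p.$$
For $i\notin\Omega_0$, different pairs $(t,i)$ use disjoint regions, all disjoint from the body. Poisson sampling gives the asserted independence.

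*Whitening.* The centered matrix $\Pi_0(y_i)_{i\in\Omega_0}$ has $m$-th singular value at least $c\gamma\sqrt n$, so $\|A_t\|\le C/\gamma$. Put $\Lambda=A_t\Gamma$ and $e_i=A_te_i^\circ$, and let $-b$ be the average of $\Lambda h_i+e_i$ over $\Omega_0$.

The matrix $n^{-1/2}(f_i)_{i\in\Omega_0}$ has orthonormal columns and is within $\lesssim\varepsilon$ of $n^{-1/2}\Pi_0H\Lambda^\top$. By (A.2), all singular values of $\Lambda$ are within $\lesssim\varepsilon$ of one, and $|b|\lesssim\varepsilon$. Identifying $\mathbb R^m$ with $\mathbb S$ through the polar factor of $\Lambda$ proves the claim.

*A consequence.* Take $k\le d$ distinct pairs $(t,i)$ with $i\notin\Omega_0$, numbered $1,\dots,k$. Let $\mathbf T$ be a $k$-linear form computed without using these factor rows or their arm observations. Then
$$|\mathbf T(\bar f_1,\dots,\bar f_k)-\mathbf T(\bar h_1,\dots,\bar h_k)|\lesssim\varepsilon\|\mathbf T\|_{\rm HS}. \tag{A.6}$$
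To see this, expand each $f$ as $h+((\Lambda-I)h+b)+e$. In each term, first condition on the factors and apply Lemma 1 to the arguments $e$. What remains is the norm of a Gaussian polynomial, to which hypercontractivity applies. Each argument other than $\bar h$ contributes a factor $\lesssim\varepsilon$.

***Step 2.*** By (A.6), for all $i\ne j$ in $\Omega_1$,
$$|f_i-h_i|\lesssim\varepsilon r,\qquad|\langle f_i,f_j\rangle-\langle h_i,h_j\rangle|\lesssim\varepsilon r.$$
Hypercontractivity also gives $|\langle h_i,h_j\rangle|\lesssim r$.

Some row in $\Omega_1$ has $|u_i|^2\ge r+1$, and $2|h(u)|^2=(|u|^2-1)^2+r-1$. The selected row $j$ therefore has $(|u_j|^2-1)^2\ge r^2/2>1$. Thus $|u_j|^2\ge1+r/\sqrt2$. Put $a=u_j/|u_j|$.

For $A,B,B'\in\mathbb S$, Wick's formula gives
$$\mathbb E\,\langle A,h\rangle\langle B,h\rangle\langle B',h\rangle=2\sqrt2\,\mathrm{tr}(ABB').$$
By the preceding bounds and (A.4), replacing every $f$ by $h$ changes $Q_t$ by $\lesssim\varepsilon$. For each possible $j$, condition on $u_j$ and apply Bernstein's inequality with $b,v\lesssim r^2/n$. We obtain
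$$\|Q_t-Q^\circ\|\lesssim\varepsilon,\qquad Q^\circ(B)=\frac{|u_j|^2}r(aa^\top B+Baa^\top)-\frac2rB.$$

The top eigenvector of $Q^\circ$ is $aa^\top$. The next eigenspace is $\{aw^\top+wa^\top:w\perp a\}$, of dimension $r-1$. Both spectral gaps equal $|u_j|^2/r\ge1/2$. Also $\langle aa^\top,h_j\rangle\ge r/2$, so the sign rule makes $v_1$ close to $aa^\top$. For $w\perp a$,
$$1+\sqrt2\langle aa^\top,h(u)\rangle=\langle a,u\rangle^2,\qquad\Big\langle\frac{aw^\top+wa^\top}{\sqrt2},h(u)\Big\rangle=\langle a,u\rangle\langle w,u\rangle.$$
Write $\xi_i=\Xi\bar f_i$. The Davis–Kahan theorem gives an orthogonal matrix $R$ with first row $a^\top$, and a linear map $\Xi^\circ$, such that
$$\|\Xi-\Xi^\circ\|\lesssim\varepsilon,\qquad\Xi^\circ\bar h(u)=\langle a,u\rangle Ru,\qquad\|\Xi\|\le\sqrt3. \tag{A.7}$$

These objects do not depend on the rows in $\Omega_2\cup\Omega_3$. On those blocks, put $g_{ti}=\langle a_t,u_{ti}\rangle$. By (A.4), (A.6) and (A.7),
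$$\|\xi_i-g_iRu_i\|_\infty\lesssim\varepsilon,\qquad\|(\xi_i-g_iRu_i)_i\|\lesssim\varepsilon\sqrt n. \tag{A.8}$$

***Step 3.*** Let $\mathbf S'=\mathbf S\times\{R_t\}$. We prove that, for some $\zeta\in\{\pm1\}$,
$$\|\hat{\mathbf S}-\zeta\mathbf S'\|_{\rm HS}\lesssim\varepsilon^{1/(16d)}. \tag{A.9}$$

*The normalized rows.* Write $\tilde u_i=\nu_i\xi_i$, where $\nu_i\le\varepsilon^{-1/4}$. By (A.8), $|(\xi_i)_1-g_i^2|\lesssim\varepsilon$. Hence $|\nu_i|g_i|-1|\lesssim\sqrt\varepsilon$ when $g_i^2\ge2\sqrt\varepsilon$, and this difference is at most one otherwise. Bernstein's inequality gives
$$\Big\|n^{-1}\sum_{i\in\Omega_2}1_{\{g_i^2<2\sqrt\varepsilon\}}u_iu_i^\top\Big\|\lesssim\varepsilon^{1/4}.$$
Together with (A.8), this yields
$$|\tilde u_i|\lesssim\sqrt r,\qquad\|(\tilde u_i-\mathrm{sgn}(g_i)Ru_i)_{i\in\Omega_2}\|\lesssim\varepsilon^{1/8}\sqrt n. \tag{A.10}$$

*The moment matrix.* For independent standard Gaussian vectors $w_t$, let
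$$P=\mathbb E\Big[\mathbf S'(w_1,\dots,w_d)^2\bigotimes_t(w_tw_t^\top-I)\Big].$$
We pass from $\hat P$ to $P$ in three moves. For the first two, expand the tensor product into its $2^d$ terms.

1. Replace $\hat{\mathbb E}$ by the average over $\Omega_2^d$ and the noise. Bernstein's inequality applies with $b,v\lesssim r^d/(pD)$, so the cost is $\lesssim\varepsilon$.
2. Replace $\tilde u_i$ by $\mathrm{sgn}(g_i)Ru_i$. Each term is a weighted Gram matrix of a Kronecker product, with weights $\mathbf X_\omega^2+\sigma_0^2\lesssim1$. By (A.10), the cost is $\lesssim\varepsilon^{1/8}$. The signs now cancel.
3. Write $\mathbf X_\omega^2+\sigma_0^2=\langle\mathbf T,\bigotimes_t\bar h(R_tu_{t\omega_t})\rangle$. Orthonormality and hypercontractivity give $\|\mathbf T\|_{\rm HS}\le C$. The block average of this function times $\bigotimes_t\bar h(R_tu_{t\omega_t})$ equals $\mathbf T$ multiplied in each mode by a Gram matrix. By (A.2), passing to the Gaussian expectation costs $\lesssim\varepsilon$, even in Frobenius norm.

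Thus $\|\hat P-P\|\lesssim\varepsilon^{1/8}$. Wick's formula gives
$$P_{\alpha\beta}=\sum_{I\subset[d]}\mathbf S'_{\alpha_I\beta_{I^c}}\mathbf S'_{\beta_I\alpha_{I^c}}.$$

*Large rank.* The terms $I=\emptyset$ and $I=[d]$ sum to $2\mathbf S'\mathbf S'^\top$. Every other term acts as $V\mapsto MV^\top M$ with $M=\mathcal M_I(\mathbf S')$, so its norm is at most $\kappa/r$. When $r>\varepsilon^{-1/(16d)}$, the Davis–Kahan theorem gives (A.9).

*Small rank.* Now suppose $r^d\le\varepsilon^{-1/16}$. For every product tensor $x$, we have $x^\top Px=2^d\langle\mathbf S',x\rangle^2$. Since $\max_\beta|\mathbf S'_\beta|\ge r^{-d/2}/2$, the selected index satisfies $|\mathbf S'_\alpha|\ge\frac12\max_\beta|\mathbf S'_\beta|$. Hence
$$|\langle\mathbf S',x_\beta\rangle-\mathbf S'_\alpha|\le2(e^{1/5}-1)|\mathbf S'_\alpha|\le\tfrac12|\mathbf S'_\alpha|.$$
All $\langle\mathbf S',x_\beta\rangle$ therefore have a common sign $\zeta$ and magnitude at least $cr^{-d/2}$. Each of the $r^d$ square roots has error $\lesssim r^{d/2}\varepsilon^{1/8}$.

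The linear system for $\hat{\mathbf S}$ is a Kronecker product of $d$ matrices whose inverses have norm at most $C\sqrt r$. The total error is $\lesssim r^{3d/2}\varepsilon^{1/8}\le\varepsilon^{1/32}$. This proves (A.9).

***Step 4.*** The tensor $\hat{\mathbf S}$ and the maps $\Xi_t$ were computed without the rows in $\Omega_3$. By (A.6), (A.7), (A.9) and hypercontractivity,
$$\max_{\omega\in\Omega_3^d}\Big|\tilde{\mathbf X}_\omega-\zeta\,\mathbf X_\omega\prod_tg_{t\omega_t}\Big|\lesssim\varepsilon^{1/(16d)}.$$
This error and the noise are both at most $\tau$. Every imposed equation is therefore satisfied by $\chi^*_{ti}=\mathrm{sgn}(g_{ti})$, with $\zeta$ absorbed into the first mode. In particular, the system is solvable.

Call $\omega\in\Omega_3^d$ *good* if both $|\mathbf X_\omega|$ and $|\mathbf X_\omega\prod_tg_{t\omega_t}|$ exceed $2\tau$. Every observation at a good position yields an equation. Both polynomials have $L^2$ norm at least $1/2$, since $\mathbb E\,\langle a,u\rangle^2uu^\top\succeq I$.

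Fix a small constant $\beta_0>0$. By anticoncentration and bounded differences, we can choose $\tau$ so that at most $\beta_0n^d$ positions are not good.

An assignment $\chi$ whose products differ from those of $\chi^*$ at more than $\beta_0n^d$ good positions survives with probability at most $e^{-c\beta_0pD}$. There are only $2^{dn}$ assignments. Hence every solution satisfies
$$\prod_t\Big(\frac1n\sum_{i\in\Omega_3}\chi_{ti}\chi^*_{ti}\Big)\ge1-4\beta_0.$$
Up to one global sign in each mode, $\chi_{ti}$ thus equals $\mathrm{sgn}(g_{ti})$ for all but $2\beta_0n$ rows.

Put $K_t=n^{-1}\sum_{i\in\Omega_3}z_{ti}u_{ti}^\top$. By (A.8), replacing $\xi_i$ by $g_iRu_i$ changes $K_t$ by $\lesssim\varepsilon$. By Hölder's inequality and the fourth-moment bound in (A.2), correcting the wrong signs changes it by at most $C\beta_0^{1/4}$. By Bernstein's inequality, the result is within $\lesssim\varepsilon$ of
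$$\pm R\,\mathbb E\big[|\langle a,u\rangle|\,uu^\top\big]=\pm\sqrt{2/\pi}\;R(I+aa^\top).$$
For $\beta_0$ small, all singular values of $K_t$ therefore lie in $[1/2,2]$. We also have $|z_{ti}|\lesssim\sqrt r$ and $\|(z_{ti})_i\|\le C\sqrt n$.

***Step 5.*** We prove that $\mathbf X=\mathcal X(\theta^*)$ for some $\theta^*\in\Theta$. Condition on the factors and on Steps 1–4. Then
$$\mathbf B:=\mathbb E\hat{\mathbf B}=\mathbf S\times\{K_t\},\qquad\mathbb E\hat M_t=U_tK_t^{-1}\mathcal M_t(\mathbf B).$$
Bernstein's inequality gives $\|\hat{\mathbf B}-\mathbf B\|_{\rm HS}\lesssim\sqrt{r^d/(pD)}\le\varepsilon/\sqrt r$. By (2.1), $\mathcal M_t(\hat{\mathbf B})$ has rank $r$ and $\|\mathcal M_t(\hat{\mathbf B})^\dagger\|\lesssim\sqrt r$. Hence
$$E_t:=\mathcal M_t(\mathbf B)\mathcal M_t(\hat{\mathbf B})^\dagger-I\quad\text{satisfies}\quad\|E_t\|_F\lesssim\varepsilon.$$
Define
$$U_t^\circ=U_tK_t^{-1}(I+E_t),\qquad\mathbf S^\circ=\mathbf B\times\{(I+E_t)^{-1}\}.$$
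Then $\mathbf X=\mathbf S^\circ\times\{U^\circ_t\}$. Since $\|\mathcal M_t(\mathbf B)\|\lesssim r^{-1/2}$, we also have $\|\mathbf S^\circ-\hat{\mathbf B}\|_{\rm HS}\lesssim\varepsilon/\sqrt r$.

Given $\hat{\mathbf B}$, the matrix $\hat U_t$ has mean $U_t^\circ$. Each row is a Poisson sum with jumps $\lesssim r^{d/2}/D$ and covariance of norm $\lesssim r/D$. Since $D\ge r^{d-1}/\varepsilon^2\ge r^2/\varepsilon^2$,
$$\|\hat U_t-U_t^\circ\|_{2,\infty}\lesssim\varepsilon,\qquad\|\hat U_t-U_t^\circ\|\lesssim\varepsilon\sqrt{p/r}.$$
In particular, all singular values of $\hat U_t$ lie in $[c\sqrt p,C\sqrt p]$.

Let $E_t'=(\hat U_t^\top U_t^\circ)^{-1}\hat U_t^\top(\hat U_t-U_t^\circ)$, so that $\|E_t'\|\lesssim\varepsilon/\sqrt r$. Set
$$U_t^*=U_t^\circ(I+E_t'),\qquad\mathbf S^*=\mathbf S^\circ\times\{(I+E'_t)^{-1}\}.$$
These parameters represent $\mathbf X$ and satisfy
$$\hat U_t^\top(U_t^*-\hat U_t)=0,\qquad\|U_t^*-\hat U_t\|_{2,\infty}\lesssim\varepsilon,\qquad\|\mathbf S^*-\hat{\mathbf B}\|_{\rm HS}\lesssim\varepsilon/\sqrt r.$$
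They therefore define a point $\theta^*\in\Theta$.

***Step 6.*** Condition on everything except the reserved observations. Put $\eta=\sqrt\varepsilon$ and $\|\cdot\|_*=p^{-d/2}\|\cdot\|_{\rm HS}$. Let $\mathcal V$ be the space of directions $\dot\theta=(\dot{\mathbf T},\dot V_1,\dots,\dot V_d)$ with $\hat U_t^\top\dot V_t=0$ for all $t$. It has dimension $\rm df$. Give it the norm
$$[\dot\theta]^2=\|\dot{\mathbf T}\|_{\rm HS}^2+\frac1{pr}\sum_t\|\dot V_t\|_F^2.$$

*The derivative is nearly constant on $\Theta$.* For $I\subset[d]\setminus\{t\}$, let $w_I(\omega)=\bigotimes_{s\in I}u^*_{s\omega_s}$. We have $|w_I|^2\lesssim r^{d-1}\le\varepsilon^3N/p$. Bernstein's inequality gives, for all $t,i,I$,
$$\sum_{\text{reserved }\omega:\ \omega_t=i}w_I(\omega)w_I(\omega)^\top\preceq C\frac Np\,\mathrm{Id}. \tag{A.11}$$

For $\theta\in\Theta$, write its rows as $u^*_{ti}+\Delta_{ti}$ and its core as $\mathbf S^*+\boldsymbol\Delta$. Then $|\Delta_{ti}|\le2\eta$ and $\|\boldsymbol\Delta\|_{\rm HS}\le2\eta/\sqrt r$.

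By multilinearity, entry $\omega$ of $(J_\theta-J_{\theta^*})\dot\theta$ is a sum of boundedly many terms. Each term is, for some $t$, an order-$(d-1)$ tensor $\mathbf R_{\omega_t}$ evaluated at arguments $u^*_{s\omega_s}$ or $\Delta_{s\omega_s}$, $s\neq t$. There are three possibilities:

- $\mathbf R_i=\dot{\mathbf T}\times_t\Delta_{ti}^\top$, of norm at most $2\eta\|\dot{\mathbf T}\|_{\rm HS}$;
- $\mathbf R_i=\boldsymbol\Delta\times_t\dot v_{ti}^\top$, of norm at most $2\eta|\dot v_{ti}|/\sqrt r$;
- $\mathbf R_i=\mathbf S^*\times_t\dot v_{ti}^\top$, of norm $\lesssim|\dot v_{ti}|/\sqrt r$, with at least one argument of type $\Delta$.

Suppose a term has $l$ arguments of type $\Delta$. Apply Cauchy–Schwarz to these arguments and (A.11) to the others. Its squared norm $\|\cdot\|_N^2$ is then at most $C\eta^{2l}p^{-1}\sum_i\|\mathbf R_i\|_{\rm HS}^2$. The same argument applies to $\|\cdot\|_*$. Hence, uniformly over $\theta\in\Theta$,
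$$\|(J_\theta-J_{\theta^*})\dot\theta\|_N+\|(J_\theta-J_{\theta^*})\dot\theta\|_*\lesssim\eta\,[\dot\theta]. \tag{A.12}$$

*Comparison of norms.* For $\dot\theta\in\mathcal V$, the $d+1$ summands of $J_{\theta^0}\dot\theta$ are mutually orthogonal. The singular value bounds of Step 5 give
$$[\dot\theta]\lesssim\|J_{\theta^0}\dot\theta\|_*\lesssim[\dot\theta].$$
By (A.12), the same holds at $\theta^*$. By (A.1), every entry of $J_{\theta^*}\dot\theta$ has square $\lesssim(r^d+pr)[\dot\theta]^2$, and $r^d+pr\le2\varepsilon^3N$.

Apply Bernstein's inequality to the empirical Gram matrix of an orthonormal basis of $J_{\theta^*}\mathcal V$, and combine the result with (A.12). It follows that, on $\mathcal V$, all the norms $\|J_\theta\dot\theta\|_N$ and $\|J_\theta\dot\theta\|_*$ with $\theta\in\Theta$ agree up to relative error $\lesssim\eta$.

*Contraction.* Put $a_k=\|J_{\theta^0}(\theta^k-\theta^*)\|_N$, so that $a_0\lesssim\eta$. Let
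$$\mathbf E_k=\mathcal X(\theta^*)-\mathcal X(\theta^k)-J_{\theta^0}(\theta^*-\theta^k).$$
Integrating along the segment from $\theta^k$ to $\theta^*$ and using (A.12) gives $\|\mathbf E_k\|_N\le\eta'a_k$, where $\eta'\lesssim\eta$.

The objective in Step 6 equals $\|Z+\mathbf E_k-J_{\theta^0}(\theta-\theta^*)\|_N$. Minimizing it projects $Z+\mathbf E_k$ onto a convex set that contains zero. This set lies in the space $J_{\theta^0}\mathcal V$, restricted to the sampled positions. If $\Pi$ is the orthogonal projection onto that space, then
$$a_{k+1}\le\|\Pi Z\|_N+\eta'a_k.$$
Here $\|\Pi Z\|_N^2$ is distributed as $\sigma^2\chi^2_{\rm df}/N'$. Since ${\rm df}\ge p$, it is at most $(1+C/\log p)\sigma^2{\rm df}/N$.

One more integration along the segment gives $\|\hat{\mathbf X}^k-\mathbf X\|_*\le(1+1/\log p)a_k$. Solving the recursion proves (3.1). $\square$

### A.3 Proof of Theorem 2

View the first model as the case $\mathbf S_0=0$, $\rho=1$. It suffices to prove each claim with failure probability $C\delta$ and then rescale $\delta$.

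***Step 1: conditioning of the core.*** Markov's inequality and anticoncentration give $c\delta\rho\le\|\mathbf S\|_{\rm HS}\le C\delta^{-1/2}$.

A fixed $r\times r$ matrix plus independent $N(0,s^2)$ entries has least singular value below $x$ with probability at most $2.35\,x\sqrt r/s$ (Sankar, Spielman and Teng, 2006). Applying this to a square submatrix of each $\mathcal M_t(\mathbf S)$ gives $\kappa\le(2r/\delta\rho)^C$. This settles the second model, and also the first when $r\le C\log(2/\delta)$.

For larger $r$ in the first model, we use the following bound (Davidson and Szarek, 2001). For $a\le b$, the singular values of a standard Gaussian $a\times b$ matrix are within $\sqrt a+x$ of $\sqrt b$, except with probability $2e^{-x^2/2}$. This gives $\kappa\le C$.

***Step 2: a decomposition.*** Condition on factors for which every $\Sigma_t$ has spectrum in $[1/2,2]$. Then $\mathbf T=\mathbf S^{(B)}$ is Gaussian, with covariance between $vI$ and $4^dvI$, where $v=2^{-d}\rho^2r^{-d}$. Put $\mu=vr^{d/2}$. By symmetry of the modes, it suffices to bound the least singular value of $\Phi=(\Phi_{12},\Phi_{13})$.

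We claim that $\Phi=\Phi'+\Phi''$, where $\Phi''$ is deterministic of rank at most one, and
$$\|\Phi''\|\le C^{r^2}\mu,\qquad\|\Phi'\|_{\rm HS}\le L\sqrt m\,\mu,\qquad1\le L\le\vartheta^C, \tag{A.13}$$
except with probability $\delta$.

The map $\Phi_{12}$ is obtained by rearranging the entries of $\mathcal M_{\{1,2\}}(\mathbf T)\mathcal M_{\{1,2\}}(\mathbf T)^\top$ and restricting to $\mathbb S$. Thus $\|\Phi\|_{\rm HS}\le2\|\mathbf T\|_{\rm HS}^2$. In the second model, this proves (A.13) with $\Phi''=0$.

In the first model, take $\Phi''=\mathbb E\Phi$. It sends $A$ to $\mathrm{tr}(A\Sigma_1)$ times a fixed pair of matrices, and has norm at most $Cvr^{d-1}$. Each of the $r^4$ entries of the Gram matrix above has variance at most $Cv^2r^{d-2}$. Hence $\mathbb E\|\Phi'\|_{\rm HS}^2\le Cm\mu^2$, and (A.13) follows.

***Step 3: the least singular value for $r\ge10$.*** Let $0<x\le1/2$. Suppose (A.13) holds and $|\Phi(A)|\le x\mu$ for some unit $A$.

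Put $\alpha=x/L$. In an orthonormal basis of $\mathbb S$, round the coordinates of $A$ independently and without bias to the lattice $(\alpha/\sqrt m)\mathbb Z^m$. The result $A'$ satisfies
$$\|A'-A\|_F\le\alpha,\qquad\mathbb E|\Phi'(A'-A)|^2\le\frac{\alpha^2}m\|\Phi'\|_{\rm HS}^2\le x^2\mu^2.$$
Moreover, $\Phi''(A'-A)$ lies on a fixed segment, and is within $x\mu$ of one of $C^{r^2}$ fixed points $W$. Thus there are a lattice point $A'$ with $1/2\le\|A'\|_F\le2$ and one such $W$ for which
$$|\Phi(A')-W|\le3x\mu.$$

We take a union bound using Lemma 2. By comparing volumes, a ball of radius $s\ge\alpha$ contains at most $(Cs/\alpha)^m$ lattice points. Let $\lambda_a$ be the eigenvalues of $A'/\|A'\|_F$, and put $\varphi=\sum_{a<b}\lambda_a^2\lambda_b^2$.

- There are at most $(CL/x)^m$ points with $\varphi\ge x$. Each contributes probability at most $C^{r^2}x^{3(r^2-r)/4}$.
- If $\varphi<x$, then $1-\max_a\lambda_a^2\le2\varphi<2x$. So $A'$ is within $C\sqrt x$ of a rank-one symmetric matrix of norm at most two. There are at most $(C/\sqrt x)^r(CL/\sqrt x)^m$ such points. Each contributes at most $C^{r^2}x^{(r^2-r)/2}$.

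In both cases the total exponent of $x$ is $(r^2-5r)/4\ge r^2/8$. The total probability is therefore at most $((CL)^8x)^{r^2/8}$. Taking $x=\delta(CL)^{-8}$ proves (3.2).

***Step 4: the least singular value for $r<10$.*** The function $\det\Phi_{12}$ is a homogeneous polynomial of degree $2m$ in $\mathbf T$. It is nonzero, because $\Phi_{12}$ is the identity for $\mathbf T=\sum_ae_a\otimes e_a\otimes e_1\otimes\dots\otimes e_1$.

Write $\mathbf T$ as $N(0,vI)$ plus an independent remainder, and condition on the remainder. The top-degree Hermite component does not depend on the remainder, so the $L^2$ norm of the determinant is at least $cv^m$. By anticoncentration, $|\det\Phi_{12}|\ge c\delta^{2m}v^m$ except with probability $\delta$. Since $\|\Phi_{12}\|\le\|\mathbf T\|^2_{\rm HS}\le C/\delta$ and $m$ is bounded, (3.2) follows.

***Step 5: conclusion.*** Set aside $p$ observations. By (A.1), the bound on $p^{-1}U_t^\top U_t$ and Bernstein's inequality, their root mean square is $(1+o(1))\|\mathbf S\|_{\rm HS}$. Round it to the nearest power of two on the logarithmic scale, and divide all responses by the result. The rescaled core has norm in $[1/2,2]$.

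Given $\mathbf S$, at most three powers of two have this property. Apply Theorem 1 to each, with $\kappa=\vartheta^C$ and $\gamma=\vartheta^{-C}r^{-d/2}$, and then undo the scaling. The hypotheses of Theorem 1 hold when $C_1$ is large. $\square$

### A.4 Proof of Theorem 3

First reveal all the factors. Estimating $\mathbf S$ is then a Gaussian linear regression with prior covariance $r^{-d}I$ and regressors $x_\omega=\bigotimes_tu_{t\omega_t}$. Let $\Gamma=\bigotimes_t(U_t^\top U_t/p)$. By operator convexity of the inverse, the Bayes risk satisfies
$$\mathbb E\,\mathrm{tr}\Big[\Gamma\Big(r^dI+\sigma^{-2}\sum x_\omega x_\omega^\top\Big)^{-1}\Big]\ge\mathbb E\,\mathrm{tr}\big[\Gamma(r^dI+\sigma^{-2}N\Gamma)^{-1}\big].$$
We have $\Gamma\succeq cI$ with probability at least $1/2$, and $\sigma^2r^d\le N$. The risk is thus at least $c\sigma^2r^d/N$.

Next reveal $\mathbf S$ and $U_2,\dots,U_d$ instead. Each row of $U_1$ is a regression with prior covariance $I$ and $N/p$ expected observations. The regressors have second moment
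$$\Gamma'=\mathcal M_1(\mathbf S)\Big(\bigotimes_{t\ge2}U_t^\top U_t/p\Big)\mathcal M_1(\mathbf S)^\top.$$
By Step 1 of Section A.3, $\Gamma'\succeq cI/r$ with probability at least $c$. The same argument bounds the risk below by
$$\mathbb E\,\mathrm{tr}\big[\Gamma'(I+\sigma^{-2}(N/p)\Gamma')^{-1}\big]\ge c\sigma^2pr/N.$$
The larger of the two bounds is at least $c\sigma^2{\rm df}/N$. $\square$

## B. Technical Lemmas

**Lemma 1.** *Let $q\ge2$. Let $e_1,\dots,e_k$ be independent random vectors with $\|\langle w,e_j\rangle\|_{L^q}\le a|w|$ for all $w$ and $j$. Then every $k$-linear form satisfies $\|\mathbf T(e_1,\dots,e_k)\|_{L^q}\le a^k\|\mathbf T\|_{\rm HS}$.*

**Lemma 2.** *Let $\mathbf T\in(\mathbb R^r)^{\otimes d}$ be Gaussian with any mean and with covariance $\succeq vI$, and let $\Phi=(\Phi_{12},\Phi_{13})$. Let $A\in\mathbb S$ have eigenvalues $\lambda_a$ with $\sum_a\lambda_a^2=1$, and put $\varphi=\sum_{a<b}\lambda_a^2\lambda_b^2$. For all $W\in\mathbb S^2$ and $x>0$,*
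$$\mathbb P\big(|\Phi(A)-W|\le xvr^{d/2}\big)\le C^{r^2}\min\{x^{1/2},\,x\varphi^{-1/4}\}^{r^2-r}.$$

### B.1 Proofs of Technical Lemmas

**Proof of Lemma 1.** For a matrix $M$ with rows $M_l$, the triangle inequality in $L^{q/2}$ gives
$$\big\|\,|Me_j|\,\big\|_{L^q}^2\le\sum_l\|\langle M_l,e_j\rangle\|_{L^q}^2\le a^2\|M\|_F^2.$$
Apply this conditionally, one argument at a time. $\square$

**Proof of Lemma 2.** *Reduction to a characteristic function.* Put $\varrho=xvr^{d/2}$. Let $P,Q$ be independent $N(0,2m\varrho^{-2}I)$ vectors in $\mathbb S$. The probability in question is at most
$$e^m\,\mathbb E\,e^{-m|\Phi(A)-W|^2/\varrho^2}\le e^m\,\mathbb E_{P,Q}\big|\mathbb E_{\mathbf T}\,e^{\mathrm i\langle\Phi(A),(P,Q)\rangle}\big|.$$
The inner product is the quadratic form in $\mathbf T$ with matrix
$$A\otimes(P\otimes I+I\otimes Q)\otimes I_{r^{d-3}}.$$

Write the eigenvalues of $P$ and $Q$ as $\sqrt{2mr}\,s_j/\varrho$ and $\sqrt{2mr}\,s'_l/\varrho$. The vectors $s,s'$ are independent, each with density
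$$\mathcal Z^{-1}|\Delta(s)|\,e^{-r|s|^2/2},\qquad\Delta(s)=\prod_{j<k}(s_k-s_j).$$
For $g\sim N(b,v)$ and any $b$, we have $|\mathbb Ee^{\mathrm itg^2}|\le(1+4v^2t^2)^{-1/4}$. Split off an independent $N(0,vI)$ part of $\mathbf T$ and diagonalize the quadratic form.

Put $y_{jl}=(s_j+s_l')^2/x^2$. Using $(1+t)^{r^{d-3}}\ge1+r^{d-3}t$ and $8m\ge r^2$, the characteristic function has modulus at most
$$\prod_{j,l}\prod_a(1+\lambda_a^2y_{jl})^{-1/4}\le\prod_{j,l}(1+y_{jl}+\varphi y_{jl}^2)^{-1/4}.$$
Define
$$\mathcal I(\eta)=\mathbb E\prod_{j,l}\Big(1+\frac{(s_j+s'_l)^2}{\eta^2}\Big)^{-1/2}.$$
We have both $1+y+\varphi y^2\ge1+y$ and $1+y+\varphi y^2\ge\frac12(1+\sqrt\varphi\,y)^2$. With Jensen's inequality in the first case, the probability is at most
$$C^{r^2}\min\{\mathcal I(x)^{1/2},\ \mathcal I(x\varphi^{-1/4})\}.$$
It remains to prove that $\mathcal I(\eta)\le C^{r^2}\eta^{r^2-r}$.

*The eigenvalue integral.* By Cauchy's determinant identity,
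$$\frac{|\Delta(s)\Delta(s')|}{\prod_{j,l}|s_j+s'_l+\mathrm i\eta|}=\Big|\det\Big(\frac1{s_j+s'_l+\mathrm i\eta}\Big)_{j,l}\Big|\le r!\,\eta^{-r}.$$
Therefore $\mathcal I(\eta)\le\mathcal Z^{-2}\,r!\,(2\pi/r)^r\,\eta^{r^2-r}$.

To bound $\mathcal Z$ below, restrict its defining integral to $s_j\in[(j-\frac12)/r,\ j/r]$. There $|s_k-s_j|\ge|k-j|/(2r)$. Since $k!/r^k\ge e^{-r}$,
$$\mathcal Z\ge(2r)^{-r}e^{-r^2/2}\prod_{k=1}^{r-1}\frac{k!}{(2r)^k}\ge C^{-r^2}.$$
This gives the required bound on $\mathcal I(\eta)$. $\square$
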